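# Zero products of Toeplitz operators on Bergman and Fock spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nonzero real-valued functions $f,g\in C_c^\infty(\mathbb D)$ such that $T_fT_g=0$ on the Bergman space of the unit disc. This settles the zero product problem in the negative. The construction works on every bounded domain in $\mathbb C^d$ and on the Fock space in every dimension. The singular values of $T_f$ decay doubly exponentially along a subsequence.

## 1. Introduction

Let $\Omega\subset\mathbb C^d$ be a domain, $dV$ Lebesgue measure, and $w>0$ a smooth weight on $\Omega$ with
$$\int_\Omega |z|^{2n}w\,dV\le \exp\big(C(1+n)^2\big),\qquad n=0,1,2,\dots \tag{1}$$
Let $H$ be the space of holomorphic functions in $L^2(\Omega,w\,dV)$. Examples are the Bergman space of any bounded domain, the standard weighted Bergman spaces of the ball, and the Fock space ($\Omega=\mathbb C^d$, $w=e^{-|z|^2}$). For bounded $f$, the Toeplitz operator $T_f$ on $H$ is defined by $\langle T_fv,u\rangle=\int fv\bar u\,w\,dV$.

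The *zero product problem* asks whether $T_fT_g=0$, with $f,g$ bounded, forces $f=0$ or $g=0$. On the Hardy space of the circle it does, by Brown and Halmos [BH]; Aleman and Vukotić [AV] extended this to any number of factors. For the Bergman space of the disc the problem is stated in [AC1]. It is recorded as open in [Q], as is the problem for the Fock space over $\mathbb C$.

### Previous results

On the disc, Ahern and Čučković gave a positive answer when both symbols are harmonic [AC2] and when one is radial [AC3].

Luecking [Lu] proved that a nonzero compactly supported function never gives an operator of finite rank. Rozenblum and Shirokov [RS] and Choe [Ch] extended this to several variables. Refining Luecking's theorem, Le [Le] gave a positive answer when one symbol is quasihomogeneous. Qin, Liu and Huang [QLH] recently allowed one symbol to be any finite sum of quasihomogeneous functions. For positive results in several variables see [CHS, LT].

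Counterexamples were known in other settings:

- Bauer and Le [BL] found three bounded radial symbols with zero product on the Fock space.
- Çelik and Zeytuncu [CZ] found nilpotent Toeplitz operators on certain unbounded Reinhardt domains in $\mathbb C^2$.
- Qin [Q] found two bounded symbols with zero product on the Fock space for $d\ge2$, and an example involving an unbounded symbol for $d=1$.

To my knowledge, no counterexample was known on any bounded domain.

### New results

**Theorem 1.** *Assume (1), and let $U\subset\Omega$ be open and nonempty. There are nonzero real-valued $f,g\in C_c^\infty(U)$ such that*
$$T_fT_g=T_gT_f=0 .$$

**Theorem 2.** *The symbols in Theorem 1 can be chosen with two further properties.*

*(a) For some $c>0$, the singular values satisfy $s_n(T_f)\le\exp(-\exp(n^c))$ for infinitely many $n$.*

*(b) There is a real-valued $\tilde f\in C_c^\infty(U)$ with $T_{\tilde f}T_g=T_gT_{\tilde f}=0$ and $T_fT_{\tilde f}\ne T_{\tilde f}T_f$.*

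Part (a) concerns the quantitative side of the finite rank theorem, a question that arises from the perturbed Landau Hamiltonian [RS, PR]. On the Fock space over $\mathbb C$, every nonzero, continuous, compactly supported symbol $V\ge0$ satisfies $\log s_n(T_V)=-n\log n+O(n)$ [RW, MR]. Pushnitski and Rozenblum [PR] proved the same law for a class of sign-changing symbols, and Rozenblum [R] proved lower bounds of the same order for radial symbols. Part (a) shows that the law fails for general smooth real symbols, although $T_f$ must have infinite rank.

Part (b) gives a counterexample on the disc to the conjecture of Louhichi and Rao [LR] that two Toeplitz operators commuting with a third, non-scalar one commute with each other.

### The idea

Take $d=1$ and $h(z)=N(z/\rho)^k$, with $k$ much larger than $\log N$ but much smaller than $N$. The unimodular function $E=e^{h-\bar h}$ is extremely close to $1$ on a slightly smaller disc than $|z|<\rho$. Near $|z|=\rho$ it oscillates so fast that it can be cut off almost unnoticed. The form $\int Ev\bar u\,dV$ then nearly vanishes when $v$ is in the range of $\partial+h'$, and this range has codimension $k-1$ in the polynomials.

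Using $E$, we perturb a symbol slightly so that its operator becomes extremely close to one of small rank. We do this while keeping a prescribed finite-dimensional space almost in the kernel. Applying this step to two symbols alternately makes their ranges orthogonal in the limit.

Reduction modulo $\partial+h'$ is classical in the theory of oscillatory integrals [Ph]. Alexandrov and Rozenblum [AR] used primitives of symbols in the finite rank problem. The proof below is self-contained.

## 2. Preliminaries

Write $\Delta_r=\{z:|z_l|<r\text{ for all }l\}$, $\partial_l=\partial/\partial z_l$ and $\|v\|_r=\sup_{\Delta_r}|v|$. The norm of $H$ is $\|\cdot\|$. Translations and dilations preserve (1), so we may assume $\overline\Delta_{20}\subset U$. The letters $C,c$ denote positive constants that depend only on this normalized space and may change from line to line. We have
$$\|v\|_{20}\le C\|v\|\quad(v\in H),\qquad \|z^\alpha\|\le e^{C(1+|\alpha|)^2}. \tag{2}$$

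For $\phi\in C_c^\infty(\Delta_2)$ put
$$B_\phi(v,u)=\int\phi\,v\bar u\,dV,\qquad S_\phi v=\big(T_{\phi/w}v,\;T_{\bar\phi/w}v\big)\in H\oplus H .$$
The two components of $S_\phi$ have the forms $B_\phi$ and $B_{\bar\phi}$. The operator $S_\phi$ is compact, and $\|S_\phi\|\le C\sup|\phi|$.

**Tame subspaces.** A subspace $\mathcal A\subset H$ is *$X$-tame* if
$$\|a\|\le e^X\|a\|_3\qquad\text{for all }a\in\mathcal A .$$

**Gevrey classes.** Let $\partial_x^\alpha$ denote real partial derivatives, and let $|F|_p=\max_{|\alpha|\le p}\sup|\partial_x^\alpha F|$. Then $|FG|_p\le2^p|F|_p|G|_p$. For $K\ge1$, write $F\in\mathcal G(K)$ if
$$|\partial_x^\alpha F|\le e^KK^{|\alpha|}\,(|\alpha|!)^2\qquad\text{for all }\alpha .$$
We also use both notations on subsets. We need three standard facts.

**(G1)** Sums, products and first derivatives of functions in $\mathcal G(K)$ lie in $\mathcal G(4K)$. If $v$ is holomorphic and $\|v\|_3\le e^K$, then $v,\bar v\in\mathcal G(K)$ on $\Delta_2$. These statements follow from the Leibniz rule and Cauchy's estimates.

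**(G2)** If $F\in\mathcal G(K)$ is supported in $\overline\Delta_2$, then $|\hat F(\xi)|\le Ce^K\exp(-c\sqrt{|\xi|/K})$. To see this, integrate by parts about $c\sqrt{|\xi|/K}$ times.

**(G3)** For $s>0$ and $0<\delta\le1$ there is a radial $\eta\in\mathcal G(C/\delta)$ on $\mathbb C$ with $0\le\eta\le1$, equal to $1$ for $|t|\le s$ and to $0$ for $|t|\ge s+\delta$. It is obtained by convolving the indicator of a disc with a rescaled copy of the bump $\exp(-1/(1-|t|^2))$.

## 3. Three lemmas

**Lemma 1 (dual differential operators).** *Let $X$ be large, let $\mathcal A$ be $X$-tame, and put $m=\lceil2X\rceil$. Then $n=\dim\mathcal A\le CX^d$. For any orthonormal basis $a_1,\dots,a_n$ of $\mathcal A$ there are operators $D_i=\sum_{|\alpha|\le m}k_{i\alpha}(z)\partial^\alpha$, with holomorphic coefficients satisfying $\|k_{i\alpha}\|_4\le Ce^X$, such that*
$$D_ia_j=\delta_{ij}\quad\text{identically on }\Delta_4 .$$

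*Proof.* Let $J_za$ be the Taylor polynomial of $a\in H$ at $z$, of total degree $m$. For $z,\zeta\in\Delta_4$, the function $\tau\mapsto a(z+\tau(\zeta-z))$ is bounded by $\|a\|_{20}$ for $|\tau|\le2$. Hence
$$\|a-J_za\|_4\le C2^{-m}\|a\|\qquad(z\in\Delta_4).$$
Since $Ce^X2^{-m}<1$, the map $J_0$ is injective on $\mathcal A$. This bounds the dimension.

By tameness and Hahn–Banach, there are functionals $\lambda_i$ on $H^\infty(\Delta_4)$ with $\|\lambda_i\|\le e^X$ and $\lambda_i(a_j)=\delta_{ij}$. Put
$$D_i^0a(z)=\lambda_i(J_za)=\sum_{|\alpha|\le m}\frac{\lambda_i((\cdot-z)^\alpha)}{\alpha!}\,\partial^\alpha a(z).$$
The coefficients are polynomials, bounded on $\Delta_4$ by $e^X8^{|\alpha|}/\alpha!\le Ce^X$. The entries of the holomorphic matrix $G=(D_i^0a_j)$ differ from $\delta_{ij}$ by at most $Ce^X2^{-m}\le1/(2n)$. So $G^{-1}$ exists on $\Delta_4$ and has row-sum norm at most $2$. Take $D_i=\sum_j(G^{-1})_{ij}D_j^0$. ∎

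**Lemma 2 (compactly supported primitives).** *Let $K\ge X\ge16$, $1\le s\le7/4$ and $\delta>0$. Let $F\in\mathcal G(K)$ be supported in $\overline\Delta_s$, with $|\int F\bar z^\beta dV|\le\delta s^{|\beta|}$ for all $\beta$.*

*(a) We can write $F=\sum_l\partial_l\psi_l+\varepsilon$, where $\psi_l\in\mathcal G(CK)$ and $\varepsilon\in\delta\,\mathcal G(CX)$ are supported in $\overline\Delta_{s+2/X}$.*

*(b) Suppose also that $s\le3/2$ and $|\int Fz^\beta dV|\le\delta s^{|\beta|}$ for all $\beta$. Then $F=\sum_{l,j}\partial_l\bar\partial_j\psi_{lj}+\varepsilon$, where $\psi_{lj}\in\mathcal G(CK)$ and $\varepsilon\in\delta\,\mathcal G(CX)$ are supported in $\overline\Delta_{s+4/X}$.*

*Proof.* (a) Take a radial $\eta\in\mathcal G(CX)$ equal to $1$ for $|t|\le s+1/X$ and to $0$ for $|t|\ge s+2/X$. Let $\mathcal C_l$ be convolution in $z_l$ with $1/(\pi\bar z_l)$. Then $\partial_l\mathcal C_l=I$. Moreover, $\mathcal C_l$ commutes with derivatives and is bounded in the supremum norm on functions supported in $\overline\Delta_2$.

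If $G$ vanishes for $|z_l|>s$, then
$$G=\partial_l\big(\eta(z_l)\,\mathcal C_lG\big)+R_lG,\qquad R_lG=-(\partial\eta)(z_l)\,\mathcal C_lG .$$
Applying this for $l=1,\dots,d$ gives the decomposition, with
$$\psi_l=\eta(z_l)\,\mathcal C_lR_{l-1}\cdots R_1F\in\mathcal G(CK)$$
and
$$\varepsilon=R_d\cdots R_1F=(-\pi)^{-d}\prod_l\frac{(\partial\eta)(z_l)}{\bar z_l}\;\sum_\beta\bar z^{-\beta}\int F(\zeta)\bar\zeta^\beta\,dV(\zeta). \tag{3}$$
Where all $|z_l|\ge s+1/(2X)$, the series is antiholomorphic and bounded by $\delta(CX)^d$. Cauchy's estimates give $\varepsilon\in\delta\,\mathcal G(CX)$.

(b) Start from the decomposition in (a), and define
$$\theta_l(z)=\frac1{2\pi i}\int_0^{2\pi}te^{-it}\psi_l(e^{it}z)\,dt,\qquad \psi_l'=\psi_l+\sum_j\partial_j(z_j\theta_l-z_l\theta_j).$$
These functions lie in $\mathcal G(CK)$ and are supported in $\overline\Delta_{s+2/X}$. By antisymmetry, $\sum\partial_l\psi_l'=\sum\partial_l\psi_l$.

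Let $v$ be a homogeneous holomorphic polynomial of degree $q$. Then $\int\theta_lv=(q+1)^{-1}\int\psi_lv$, and integration by parts gives
$$\int\psi_l'v=\int\psi_lv-(q+1)\int\theta_lv+\sum_j\int\theta_j\,\partial_j(z_lv)=-\frac1{q+1}\int(F-\varepsilon)z_lv .$$
The function $(\partial\eta)(t)/\bar t$ is radial, so angular integration in (3) gives $\int\varepsilon z_lv=0$. Thus $|\int\psi_l'z^\beta|\le2\delta s^{|\beta|}$ for all $\beta$. Apply (a) to $\overline{\psi_l'}$, with $s+2/X$ in place of $s$, and substitute the result into $F=\sum\partial_l\psi_l'+\varepsilon$. ∎

We now define the oscillating cutoff. Fix $\chi_0$ as in (G3), equal to $1$ for $|\zeta|\le1$ and to $0$ for $|\zeta|\ge2$. For integers $N\ge1$, $k\ge4$ and for $1\le\rho\le3/2$, put
$$h(t)=N(t/\rho)^k,\qquad \Theta(z)=\sum_lh(z_l),\qquad E=e^{\Theta-\bar\Theta},$$
$$\chi(z)=\prod_l\chi_0\big((z_l/\rho)^k\big),\qquad \Psi_\pm=\chi E^{\pm1},\qquad \nabla_l^\pm=\partial_l\pm h'(z_l).$$
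Then $\chi=1$ on $\overline\Delta_\rho$, and $\chi$ is supported in $\overline\Delta_{\rho2^{1/k}}\subset\Delta_2$.

Let $\mathcal W$ be the space of polynomials of degree at most $k-2$ in each variable. In one variable, $\partial\pm h'$ raises the degree by exactly $k-1$. Its range is therefore a complement to the polynomials of degree at most $k-2$. Taking tensor products, we obtain projections
$$\pi_\pm:\mathbb C[z]\to\mathcal W,\qquad \pi_\pm\nabla_l^\pm=0\quad(1\le l\le d).$$
For holomorphic $v$, let $v_{\le N}$ be its Taylor polynomial at $0$ of total degree $N$, and put $\ell_\pm v=\pi_\pm v_{\le N}$.

**Lemma 3 (oscillating cutoff).** *The following estimates hold for holomorphic $y,v,u$, with constants independent of $N,k,\rho$.*

*(a) $|\partial_x^\alpha\chi|+|\partial_x^\alpha E|\le C(CkN)^{|\alpha|}(|\alpha|!)^2$ on $\overline\Delta_{\rho2^{1/k}}$.*

*(b) $|B_{\Psi_\pm}(\nabla_l^\pm y,u)|\le Ce^{-c\sqrt N}\|y\|_2\|u\|_2$.*

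*(c) $\|\ell_\pm v\|_1\le C\|v\|_3$, and $|B_{\Psi_\pm}(v-\ell_\pm v,u)|\le Ce^{-c\sqrt N}\|v\|_3\|u\|_2$.*

*Proof.* Write $\zeta(t)=(t/\rho)^k$.

(a) Each factor of $\chi$ or $E$ has the form $F(\zeta(t))$, where $|\partial_x^\beta F|\le C(CN)^{|\beta|}(|\beta|!)^2$. To compute a derivative of order $q$ at $t_0$, replace $F$ by its Taylor polynomial of degree $q$ at $\zeta(t_0)$. The coefficients of this polynomial are at most $C(CN)^qq!$. Since $|\zeta(t)|\le2e$ for $|t-t_0|\le1/k$, Cauchy's estimates for the powers of $\zeta(t)-\zeta(t_0)$ and their conjugates contribute a further factor at most $(Ck)^qq!$.

(b) We have $E^{\pm1}\nabla_l^\pm y=\partial_l(E^{\pm1}y)$, so the form equals $-\int E^{\pm1}y\bar u\,\partial_l\chi\,dV$. Normalize $\|y\|_2=\|u\|_2=1$, freeze the other variables, and substitute $\zeta=\zeta(z_l)$. Up to a factor of modulus at most one, the integral in $z_l$ becomes
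$$\int e^{\pm2iN\operatorname{Im}\zeta}\,(\partial\chi_0)(\zeta)\sum_t y(t(\zeta))\,\overline{u(t(\zeta))\,t'(\zeta)}\;dV(\zeta).$$
The sum runs over the $k$ branches $t(\zeta)=\rho\zeta^{1/k}$. On each disc of radius $1/2$ centred in the annulus $1\le|\zeta|\le2$, these branches are holomorphic, with $|t|<2$ and $|t'|\le4/k$. The amplitude multiplying the exponential therefore lies in $\mathcal G(C)$, uniformly in $k$. Now apply (G2).

(c) Put $e_\alpha=(z/\rho)^\alpha$, and let $1_l$ be the $l$-th unit multi-index. For $\beta_l\ge-1$ we have
$$\pm e_{\beta+k1_l}=-\frac{\beta_l+1}{Nk}\,e_\beta+\frac1{Nk}\nabla_l^\pm(z_le_\beta),$$
where the first term on the right is absent if $\beta_l=-1$.

Let $|\alpha|\le N$. At most $N$ applications of this identity reduce $e_\alpha$ to $\pi_\pm e_\alpha$, and every multiplier $(\beta_l+1)/(Nk)$ that occurs is at most $1$. Hence $\|\pi_\pm e_\alpha\|_1\le1$, and by (b),
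$$|B_{\Psi_\pm}(e_\alpha-\pi_\pm e_\alpha,u)|\le Ce^{-c\sqrt N}(2/\rho)^{|\alpha|}\|u\|_2 .$$
The coefficient of $e_\alpha$ in $v$ has modulus at most $(\rho/3)^{|\alpha|}\|v\|_3$. Sum over $|\alpha|\le N$, and use $\|v-v_{\le N}\|_2\le Ce^{-cN}\|v\|_3$. ∎

## 4. The inductive step

**Proposition 4.** *There is a constant $A\ge2$ such that the following holds for all sufficiently large $X$. Put $Y=e^X$, and let $1\le r\le4/3$. Let $\mathcal A$ be $X$-tame, and let $\phi\in\mathcal G(X^{22})$ satisfy*
$$\operatorname{supp}\phi\subset\overline\Delta_r,\qquad|\phi|\le2,\qquad\|S_\phi|_{\mathcal A}\|\le\exp(-X^9).$$
*Then there are a function $\phi'\in\mathcal G(Y^{22})$ supported in $\overline\Delta_{r+7/X}$ and an $X^A$-tame subspace $\mathcal A'$ such that*
$$|\phi'-\phi|_X\le e^{-X},\qquad\mathcal A'\perp\mathcal A,\qquad\|S_{\phi'}|_{(\mathcal A')^\perp}\|\le\exp(-Y^9).$$

*Proof.* Use the cutoff of Lemma 3 with
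$$N=\lceil Y^{20}\rceil,\qquad k=\lceil X^{25}\rceil,\qquad\rho=r+6/X .$$
It is supported in $\overline\Delta_{r+7/X}$.

Call a quantity *moderate* if its size is at most $\exp(X^C)$, and *negligible* if its size is at most $\exp(-cY^{10})$. A moderate multiple of a negligible quantity is negligible. A holomorphic function is moderate on $\Delta_s$ if its supremum there is moderate. We use three elementary observations.

- On polynomials of degree at most $X^C$, the coefficient $\ell^2$-norm, the norms $\|\cdot\|_s$ for $1\le s\le20$, and the norm of $H$ are equivalent up to moderate factors. This follows from (2).
- Applying at most $X^C$ operators $\partial_l$ or $\nabla_l^\pm$ to a function moderate on $\Delta_4$ gives a function moderate on $\Delta_3$. This follows from Cauchy's estimates, since $h'$ is moderate on $\Delta_4$.
- If a square matrix of size at most $X^C$ has moderate entries and $1/\det$ is moderate, then its inverse is moderate. This follows from Cramer's rule.

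Call a holomorphic function $y$ *$\pm$-null* if $\sup_{\|u\|_2\le1}|B_{\Psi_\pm}(y,u)|$ is negligible, the supremum being over holomorphic $u$. By Lemma 3, for $y$ moderate on $\Delta_3$,
$$\nabla_l^\pm y\text{ is }\pm\text{-null},\qquad\text{and }y\text{ is }\pm\text{-null if }\ell_\pm y=0. \tag{4}$$

**Step 1: representing $\phi$ by operators adapted to $\mathcal A$.**

Take $a_i$, $D_i$, $n$ and $m$ from Lemma 1. If $\mathcal A=0$, all sums over $i$ below are empty. Let $D_i^tF=\sum_\alpha(-\partial)^\alpha(k_{i\alpha}F)$ be the formal transpose of $D_i$. Let $\mathscr L$ be the list of operators
$$L_0F=F-\sum_iD_i^t(a_iF),\qquad L_{il}F=D_i^t\partial_lF .$$
Their transposes are $I-\sum a_iD_i$ and $-\partial_lD_i$. Hence
$$L^ta=0\qquad(L\in\mathscr L,\ a\in\mathcal A). \tag{5}$$

Write $\bar LF=\overline{L\bar F}$. Differential operators in $\partial$ with holomorphic coefficients commute with the conjugates of such operators. Expanding $I=L_0+\sum D_i^ta_i$ and its conjugate, we get
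$$\phi=L_0\bar L_0\phi+\sum_i\bar L_0D_i^t(a_i\phi)+\sum_jL_0\overline{D_j^t}(\bar a_j\phi)+\sum_{i,j}D_i^t\overline{D_j^t}(a_i\bar a_j\phi). \tag{6}$$

Put $s=r+1/X$. We claim that for all $\beta$,
$$|B_\phi(a_i,z^\beta)|+|B_{\bar\phi}(a_i,z^\beta)|\le e^{-cX^3}s^{|\beta|}.$$
For $|\beta|\le X^4$, the left side is at most $\exp(-X^9+CX^8)$, by the hypothesis and (2). For $|\beta|>X^4$, it is at most $Cr^{|\beta|}$, because $|\phi|\le2$. Both bounds imply the claim.

Expanding $a_j$ in its Taylor series, whose coefficients are $O(20^{-|\gamma|})$, gives the same estimate with $a_jz^\beta$ in place of $z^\beta$. So Lemma 2(a) applies to $a_i\phi$ and $a_j\bar\phi$, and Lemma 2(b) applies to $a_i\bar a_j\phi$, all with $\delta=e^{-cX^3}$ and $K=CX^{22}$.

Put $p=\lceil X\rceil+2m+2$, so that $p\le CX$. On any subset of $\Delta_2$, the Leibniz rule and Cauchy's estimates give
$$|L\bar L'F|_X\le e^{CX^2}|F|_p\qquad(L,L'\in\mathscr L). \tag{7}$$
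The same holds when $L$ or $L'$ is replaced by some $D_i^t$. The remainders in Lemma 2 satisfy $|\varepsilon|_p\le\delta e^{CX^2}$. Substituting into (6), we obtain
$$\phi=\sum_{L,L'\in\mathscr L}L\bar L'\psi_{LL'}+\varepsilon_0,\qquad|\varepsilon_0|_X\le e^{-cX^3}, \tag{8}$$
where each $\psi_{LL'}\in\mathcal G(X^{23})$ is supported in $\overline\Delta_{r+5/X}$.

**Step 2: inserting the oscillation.**

Expand $\psi_{LL'}$ in a Fourier series on $(-\pi,\pi)^{2d}\supset\overline\Delta_2$. Let $P_{LL'}$ be the partial sum over frequencies $|\xi|\le X^{100}$. By (G2), $|P_{LL'}-\psi_{LL'}|_p\le e^{-X^3}$ on $\Delta_2$. Define
$$\phi^0=\chi\sum_{L,L'}L\bar L'(EP_{LL'}).$$
Since $\chi=1$ on the supports of the $\psi_{LL'}$,
$$\phi^0-\phi=\chi\sum_{L,L'}L\bar L'\Big(E(P_{LL'}-\psi_{LL'})+(E-1)\psi_{LL'}\Big)-\varepsilon_0 .$$

On the support of $\chi$ we have $|E|_p+|\chi|_p\le e^{CX^2}$, by Lemma 3(a) and $\log N\le CX$. For $|t|\le r+5/X$ and $j\le p$,
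$$|h^{(j)}(t)|\le Nk^j(|t|/\rho)^{k-j}\le\exp(-cX^{24}).$$
Thus $|E-1|_p\le\exp(-cX^{24})$ on the support of $\psi_{LL'}$, while $|\psi_{LL'}|_p\le\exp(2X^{23})$. Together with (7) and (8), these bounds give
$$|\phi^0-\phi|_X\le e^{-cX^3}. \tag{9}$$

Each Fourier mode factors as
$$e^{i\operatorname{Re}(\bar\xi\cdot z)}=e^{i\bar\xi\cdot z/2}\;\overline{e^{-i\bar\xi\cdot z/2}},\qquad \bar\xi\cdot z=\sum_l\bar\xi_lz_l .$$
So $P_{LL'}$ is a sum of at most $X^C$ products $y\,\overline{y'}$, with $y,y'$ holomorphic and moderate on $\Delta_4$. Let $L^\pm=e^{\mp\Theta}Le^{\pm\Theta}$. This is the operator $L$ with each $\partial_l$ replaced by $\nabla_l^\pm$, and
$$L\bar L'(Ey\,\overline{y'})=E\,(L^+y)\,\overline{(L'^-y')}.$$
It follows that
$$\phi^0=\Psi_+\sum_{\nu=1}^Jb_\nu^+\,\overline{b_\nu^-},\qquad J\le X^C,$$
where each $b_\nu^\pm$ has the form $L^\pm y$ and is moderate on $\Delta_3$.

Repeated use of the identity
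$$a\,\nabla_l^\pm y=\nabla_l^\pm(ay)-y\,\partial_la \tag{10}$$
gives $a_iL^\pm y=y\,L^ta_i+\sum_l\nabla_l^\pm y_l$, with each $y_l$ moderate on $\Delta_3$. By (5) and (4),
$$a_ib_\nu^\pm\text{ is }\pm\text{-null for all }i,\nu. \tag{11}$$

**Step 3: an interpolation problem.**

The operator $S_{\phi^0}$ is already very close to one of small rank. To obtain tameness we will perturb the $b_\nu^\pm$, in directions that we now choose.

Put $M=J+nk^d\le X^C$. For each sign, the equations $\ell_\pm(a_i\gamma)=0$, $1\le i\le n$, impose at most $nk^d$ linear conditions on $\gamma$. So there are polynomials $\gamma_1^\pm,\dots,\gamma_J^\pm$ in $z_1$ alone, of degree less than $M$, that satisfy these equations and are orthonormal in the coefficient norm. By (4),
$$a_i\gamma_\nu^\pm\text{ is }\pm\text{-null for all }i,\nu. \tag{12}$$

Define linear maps $\Lambda,\Lambda':H^\infty(\Delta_3)\to\mathcal W^{2J}$ by
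$$\Lambda v=\big(\ell_+(b_\nu^+v),\,\ell_-(b_\nu^-v)\big)_{\nu\le J},\qquad\Lambda'v=\big(\ell_+(\gamma_\nu^+v),\,\ell_-(\gamma_\nu^-v)\big)_{\nu\le J}.$$
Both have moderate norm, by Lemma 3(c).

*Claim: $\Lambda'$ has a right inverse $\mathcal R$ of moderate norm whose values are polynomials of degree at most $X^C$.*

All polynomials in the proof of the claim have degree at most $X^C<N$, so $\ell_\pm=\pi_\pm$ on them. Fix an index $\mu$ and a monomial $q\in\mathcal W$. By symmetry between the two signs, it suffices to find a moderate polynomial $v$ of degree at most $X^C$ with
$$\pi_+(\gamma_\nu^+v)=\delta_{\mu\nu}\,q,\qquad\pi_-(\gamma_\nu^-v)=0\qquad\text{for all }\nu .$$

Take $v=(\nabla_1^-)^My$, with a polynomial $y$ to be chosen. By (10),
$$\pi_-(\gamma_\nu^-v)=\pi_-\big(y\,(-\partial_1)^M\gamma_\nu^-\big)=0 .$$
Since $\nabla_1^-=\nabla_1^+-2h'(z_1)$, the same identity gives
$$\pi_+(\gamma_\nu^+v)=\pi_+(y\,\tilde\gamma_\nu),\qquad\tilde\gamma_\nu=\big(-\partial_1-2h'(z_1)\big)^M\gamma_\nu^+ .$$

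The coefficients of $z_1^{M(k-1)},\dots,z_1^{Mk-1}$ in $\tilde\gamma_\nu$ are obtained from the coefficients of $\gamma_\nu^+$ by a triangular $M\times M$ matrix. Its entries are moderate, and its diagonal entries equal $(-2Nk\rho^{-k})^M$. So its inverse is moderate. Since the $\gamma_\nu^+$ are orthonormal, there is a functional $\lambda$ of moderate norm on the polynomials in $z_1$ of degree less than $Mk$ such that $\lambda(\tilde\gamma_\nu)=\delta_{\mu\nu}$.

Put $\omega_j(z_1)=\lambda((\cdot-z_1)^j)/j!$. Taylor's formula gives $\sum_{j<Mk}\omega_j\,\partial_1^j\tilde\gamma_\nu=\delta_{\mu\nu}$ identically. Choose
$$y=\sum_{j<Mk}(-\nabla_1^+)^j(\omega_jq).$$
By (10), $\pi_+(y\tilde\gamma_\nu)=\delta_{\mu\nu}\,q$. The polynomials $y$ and $v$ are moderate and have degree at most $X^C$. This proves the claim.

**Step 4: the new symbol.**

For $\tau\in\mathbb C$ put
$$c_\nu^\pm=b_\nu^\pm+\tau\gamma_\nu^\pm,\qquad\phi'=\Psi_+\sum_\nu c_\nu^+\,\overline{c_\nu^-}.$$
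For $|\tau|\le1$, the quantity $|\phi'-\phi^0|_X$ is at most a moderate multiple of $|\tau|$. So we can fix $\tau_0=\exp(-X^C)$ such that $|\phi'-\phi^0|_X\le e^{-X^3}$ whenever $|\tau|=\tau_0$. By (9), we then have $|\phi'-\phi|_X\le e^{-X}$. By (G1) and Lemma 3(a), $\phi'\in\mathcal G(CkN)\subset\mathcal G(Y^{22})$.

The polynomial $\tau\mapsto\det(\Lambda\mathcal R+\tau I)$ is monic of degree $Q=\dim\mathcal W^{2J}\le X^C$. Its modulus is therefore at least $\tau_0^Q$ at some point of the circle $|\tau|=\tau_0$. Fix such a $\tau$. Then $(\Lambda\mathcal R+\tau I)^{-1}$ has moderate norm. For $v\in H$ define the polynomial
$$v^\sharp=\mathcal R(\Lambda\mathcal R+\tau I)^{-1}(\Lambda+\tau\Lambda')v .$$
It satisfies
$$\|v^\sharp\|\le\exp(X^C)\,\|v\|_3 . \tag{13}$$

Since $\Lambda'\mathcal R=I$, we have $(\Lambda+\tau\Lambda')(v-v^\sharp)=0$. In other words, $\ell_\pm(c_\nu^\pm(v-v^\sharp))=0$ for all $\nu$. By (4), the functions $c_\nu^\pm(v-v^\sharp)$ are $\pm$-null, uniformly for $\|v\|\le1$. By (11) and (12), so are the functions $c_\nu^\pm a_i$. Finally,
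$$B_{\phi'}(v,u)=\sum_\nu B_{\Psi_+}(c_\nu^+v,\,c_\nu^-u),\qquad B_{\overline{\phi'}}(v,u)=\sum_\nu B_{\Psi_-}(c_\nu^-v,\,c_\nu^+u).$$
We conclude that
$$\|S_{\phi'}|_{\mathcal A}\|\quad\text{and}\quad\sup_{\|v\|\le1}\|S_{\phi'}(v-v^\sharp)\|\quad\text{are negligible.} \tag{14}$$

**Step 5: the new subspace.**

Let $\Pi_{\mathcal A}$ be the orthogonal projection onto $\mathcal A$. Put $S=S_{\phi'}(I-\Pi_{\mathcal A})$ and $\sigma=\frac12\exp(-Y^9)$. By (13) and (14), for large $X$,
$$\|S_{\phi'}-S\|\le\sigma,\qquad\|S(v-v^\sharp)\|\le\tfrac12\sigma\|v\|\quad(v\in H).$$
Let $\mathcal A'$ be the span of the eigenvectors of $S^*S$ with eigenvalues greater than $\sigma^2$. Since $\mathcal A\subset\ker S$, we have $\mathcal A'\perp\mathcal A$. Also
$$\|S_{\phi'}|_{(\mathcal A')^\perp}\|\le2\sigma=\exp(-Y^9).$$

For $b\in\mathcal A'$,
$$\sigma\,\|b-\Pi_{\mathcal A'}b^\sharp\|\le\|S(b-b^\sharp)\|\le\tfrac12\sigma\|b\| .$$
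Hence $\|b\|\le2\|b^\sharp\|\le2\exp(X^C)\|b\|_3$, by (13). So $\mathcal A'$ is $X^A$-tame for a constant $A\ge2$ that depends only on the normalized space $H$. ∎

## 5. Proof of Theorems 1 and 2

**The first symbol.** Let $K_z$ be the reproducing kernel of $H$ at $z$. For $z\ne0$ near $0$, the vectors $K_0$ and $K_z$ are not orthogonal, by continuity. They are not proportional, since $H$ contains the polynomials. So the operators $\langle\cdot,K_0\rangle K_0$ and $\langle\cdot,K_z\rangle K_z$ do not commute.

These two operators are norm limits of operators $T_{\beta/w}$, where $\beta\ge0$ is a Gevrey bump of integral one concentrating at $0$ or at $z$. Hence there is a function $\phi_0$ in some class $\mathcal G(K)$, supported in $\overline\Delta_1$, with $|\phi_0|\le1$, such that $T_{\operatorname{Re}\phi_0/w}$ and $T_{\operatorname{Im}\phi_0/w}$ do not commute. Choose $\kappa\in(0,1/2)$ so that this non-commutation persists for every $\phi\in C_c^\infty(\Delta_2)$ with $\sup|\phi-\phi_0|\le\kappa$.

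**The scales.** Choose $X_0$ large, and set
$$X_1=X_0^A,\qquad X_{j+2}=e^{X_j},\qquad r_0=r_1=1,\qquad r_{j+2}=r_j+7/X_j .$$
Then $X_{j+1}\ge X_j^A$ for all $j$. This is clear for $j=0,1$, and it passes from $j$ to $j+2$ because $X_j^A\ge AX_j$. Taking $X_0$ large enough, we also have $r_j\le4/3$ for all $j$, $\sum_je^{-X_j}\le\kappa$, and $\phi_0\in\mathcal G(X_0^{22})$.

**The second symbol.** Fix $\beta\in\mathcal G(C)$ supported in $\overline\Delta_1$, with $0\le\beta\le1$ and $\beta(0)=1$. Put
$$\phi_1=\beta\,\exp(iX_1^{20}\operatorname{Re}z_1)\in\mathcal G(X_1^{22}),\qquad\mathcal A_1=\{0\}.$$
For unit vectors $v,u\in H$ we have $\beta v\bar u\in\mathcal G(C)$. So (G2) gives
$$\|S_{\phi_1}\|\le C\exp(-cX_1^{10})\le\exp(-X_1^9).$$

**The iteration.** For $j=0,1,2,\dots$, apply Proposition 4 with
$$X=X_j,\qquad r=r_j,\qquad\phi=\phi_j,\qquad\mathcal A=\mathcal A_{j+1},$$
and call the outputs $\phi_{j+2}$ and $\mathcal A_{j+2}$. We verify by induction that this is allowed and that, for $j\ge1$:

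1. $\phi_j\in\mathcal G(X_j^{22})$ is supported in $\overline\Delta_{r_j}$, and $|\phi_j|\le2$;
2. $\mathcal A_j$ is $X_{j-1}$-tame;
3. $\|S_{\phi_j}|_{\mathcal A_j^\perp}\|\le\exp(-X_j^9)$;
4. $\mathcal A_{j+1}\perp\mathcal A_j$.

The hypothesis $\|S_{\phi_j}|_{\mathcal A_{j+1}}\|\le\exp(-X_j^9)$ is trivial for $j=0$. For $j\ge1$ it follows from properties 3 and 4. The output space $\mathcal A_{j+2}$ is $X_j^A$-tame, hence $X_{j+1}$-tame. The bound $|\phi_{j+2}|\le2$ follows by summing the estimates
$$|\phi_{j+2}-\phi_j|_{X_j}\le e^{-X_j}. \tag{15}$$
The remaining properties are conclusions of the proposition, since $Y=X_{j+2}$.

**The limit.** By (15), the limits $\Phi=\lim\phi_{2j}$ and $\Gamma=\lim\phi_{2j+1}$ exist uniformly together with all derivatives. They are supported in $\overline\Delta_{4/3}\subset U$, and they lie within $\kappa$ of $\phi_0$ and $\phi_1$ respectively.

Put $F_j=S_{\phi_j}\Pi_{\mathcal A_j}$ for $j\geq1$. By property 3, $F_{2j}\to S_\Phi$ and $F_{2j+1}\to S_\Gamma$ in operator norm. By property 4, $F_{2j}F_{2j+1}^*=0$. Therefore
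$$S_\Phi S_\Gamma^*=0 .$$
The four entries of this operator matrix are the products of $T_{\Phi/w}$ or $T_{\bar\Phi/w}$ with $T_{\Gamma/w}$ or $T_{\bar\Gamma/w}$. Define
$$f=\frac{\operatorname{Re}\Phi}{w},\qquad\tilde f=\frac{\operatorname{Im}\Phi}{w},\qquad g=\frac{\operatorname{Re}\Gamma}{w}.$$
Then $T_fT_g=T_{\tilde f}T_g=0$. Taking adjoints gives $T_gT_f=T_gT_{\tilde f}=0$.

We have $g\ne0$, because $\operatorname{Re}\Gamma(0)\ge1-\kappa$. By the choice of $\kappa$, the operators $T_f$ and $T_{\tilde f}$ do not commute; in particular $f\ne0$. This proves Theorem 1 and Theorem 2(b).

**Singular values.** Let $j\ge2$ be even. The space $\mathcal A_j$ is $X_{j-2}^A$-tame, and $X_{j-2}=\log X_j$. So Lemma 1 gives $\operatorname{rank}F_j\le C(\log X_j)^{Ad}$. By property 3 and (15), $\|S_\Phi-F_j\|\le Ce^{-X_j}$.

The operator $T_f$ is the average of the two components of $S_\Phi$. Hence
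$$s_{n_j}(T_f)\le Ce^{-X_j},\qquad n_j=\lfloor C(\log X_j)^{Ad}\rfloor+1 .$$
For large $j$ this is at most $\exp(-\exp(n_j^{c}))$ with $c=1/(2Ad)$. This proves Theorem 2(a). ∎
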